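\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*)}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The growth of the degree of rational sphere maps}
\author{Claude}
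\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the largest degree of a rational proper map from $\bB_n$ to
$\bB_N$ from above and below, uniformly in $n$ and $N$.
The degree is at most the larger of $\frac{N-1}{n-1}$ and
$C2^{-n}N^{1+1/(n-1)}$, and there are polynomial maps of degree at least
$c2^{-n}N^{1+1/n}(\log N)^{-1/n}$, where $c$ and $C$ are absolute constants.
These bounds determine the largest degree up to a constant factor whenever
$\log N=O(n^2)$.  They also show that D'Angelo's degree conjecture changes
from true to false when $N^{1/n}$ is of the order $2^n/n$.
For nondegenerate maps from the sphere to hyperquadrics, we prove that the
sharp order of growth is $N^{n/(n-1)}$ for every $n\geq2$.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about proper holomorphic maps $f\colon\bB_n\to\bB_N$ between
unit balls is how complicated they can be for given $n$ and $N$.
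We assume throughout that $N\geq n\geq2$.
Forstneri\v{c}~\cite{Fo} proved that such a map is rational if it is smooth
enough up to the boundary, and that its degree is then bounded in terms of
$n$ and $N$.  The degree of $f=\frac pq$, written in lowest terms, is
$\max\{\deg p,\deg q\}$.  Let $\delta(n,N)$ be the largest degree of a
rational proper map from $\bB_n$ to $\bB_N$.
With $z'=(z_1,\dots,z_{n-1})$, the Whitney maps
$(z',z_nz',\dots,z_n^{d-1}z',z_n^d)$ show that
$\delta(n,N)\geq\lfloor\frac{N-1}{n-1}\rfloor$.
D'Angelo conjectured (see~\cite{DA,DKR}) that
\[
\delta(2,N)\leq 2N-3,
\qquad
\delta(n,N)\leq\frac{N-1}{n-1}\quad\text{for } n\geq3 .
\]
For monomial maps, these inequalities are theorems of
D'Angelo--Kos--Riehl~\cite{DKR} and Lebl--Peters~\cite{LP1,LP2}.
They are also known for maps of geometric rank one when $n\geq3$~\cite{HJX},
for $N\leq4n-6$ when $n\geq7$~\cite{JY}, and for maps from $\bB_2$ to
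$\bB_3$~\cite{Fa}.  Hu, Shi, and Yuan~\cite{HSY} recently settled the case of
maps from $\bB_2$ to $\bB_4$.
The general estimate in the literature is quadratic in $N$:
\begin{equation}\label{eq:old}
\delta(n,N)\leq\frac{N(N-1)}{2(2n-3)} .
\end{equation}
It is due to Meylan~\cite{Me} for $n=2$ and to D'Angelo--Lebl~\cite{DL1} for
all $n$.

The same question arises for other domains bounded by spheres.
Al Helal, Lebl, and Nandi~\cite{HLN} proved that proper maps of ball
differences and of ball complements extend to rational proper maps of balls.
They also proved that a polynomial proper map of balls that fixes the origin is
a proper map of the complements.  Our main result is the following.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that for all $N\geq n\geq2$,
\[
c\,2^{-n}\frac{N^{1+\frac1n}}{(\log_2N)^{\frac1n}}
\;\leq\;\delta(n,N)\;\leq\;
\max\Bigl\{\frac{N-1}{n-1},\;C\,2^{-n}N^{1+\frac1{n-1}}\Bigr\}.
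\]
The lower bound is realized by polynomial maps that fix the origin.
\end{theorem}

By~\cite{HLN}, both bounds therefore hold for the largest degree of a proper
map from $\C^n\setminus\overline{\bB_n}$ to $\C^N\setminus\overline{\bB_N}$,
and the upper bound holds for proper maps of ball differences.
Since the same factor $2^{-n}$ appears on both sides, the theorem gives the
true size of $\delta(n,N)$ in a range that includes the point where the
conjecture breaks down.

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item For every $A\geq1$, in the range $n\leq N\leq2^{An^2}$ the ratio of
$\delta(n,N)$ to
\[
\frac Nn+2^{-n}N^{1+\frac1n}
\]
lies between two positive constants that depend only on $A$.
\item There are absolute constants $c_1,c_2>0$ such that for $n\geq3$,
\[
\delta(n,N)=\Bigl\lfloor\frac{N-1}{n-1}\Bigr\rfloor
\ \text{ if } N^{1/n}\leq c_1\frac{2^n}{n},
\qquad
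\delta(n,N)>\frac{N-1}{n-1}
\ \text{ if } N^{1/n}\geq c_2\frac{2^n}{n}.
\]
\item For every fixed $n\geq2$, we have $\delta(n,N)/N\to\infty$ as
$N\to\infty$.
\end{enumerate}
\end{corollary}

On the way to the upper bound we prove an estimate with no unspecified
constant.  It says that $\frac{N-1}{n-1}$ becomes a valid bound once it is
raised to the power $\frac n{n-1}$.

\begin{theorem}\label{thm:power}
Every rational proper map from $\bB_n$ to $\bB_N$ has degree at most
\[
\Bigl(\frac{N-1}{n-1}\Bigr)^{\frac n{n-1}} .
\]
\end{theorem}

For $n\geq3$, this lowers the exponent of $N$ in \eqref{eq:old}.  For $n=2$ it
does not improve on Meylan's bound.  We do not determine the exact exponent of
growth of $\delta(n,N)$ for fixed $n$; our results place it between
$1+\frac1n$ and $1+\frac1{n-1}$.

We do find the exact exponent when the target may be a hyperquadric, that is,
the zero set in $\bP^N$ of a nondegenerate indefinite hermitian form.
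Some hypothesis is then needed, because D'Angelo and Lebl~\cite{DL2} showed
that no degree estimate holds for all such maps.
We call a rational map from the sphere to a hyperquadric \emph{nondegenerate}
if the image of a general hyperplane of $\bP^n$ spans a hyperplane of $\bP^N$.
This is finite nondegeneracy in the sense of Lamel~\cite{La} at a general
point.

\begin{theorem}\label{thm:quadric}
Let $n\geq2$.  A nondegenerate rational map from $S^{2n-1}$ to a hyperquadric
in $\bP^N$ has degree at most $N^{n/(n-1)}$.  For infinitely many $N$, there is
such a map of degree at least $\frac1{44}N^{n/(n-1)}$.
\end{theorem}

To prove the upper bounds, we restrict the map to a general line and write its
degree as a sum $\varphi_1+\varphi_2+\cdots$, where $\varphi_k$ counts the
minimal syzygies of degree at least $k$.
Moving the line relates consecutive terms.  This step is the idea behind the
Grauert--M\"ulich theorem (see~\cite{OSS}), and it leads to a bound for the
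tail of the sum.  The terms themselves are ranks of projections that satisfy
orthogonality relations to high order.  We bound them by a version of the method
of Delsarte, Goethals, and Seidel~\cite{DGS}.
The incidence of points and hyperplanes also underlies~\cite{HSY,Me}.
Orthogonality and restriction to general linear subspaces were applied to the
gap problem by Gao and Ng~\cite{GN}, and initial monomials were applied to
hyperquadric maps by Grundmeier, Lebl, and Vivas~\cite{GLV}.

In section~\ref{sec:syzygies}, we study the syzygies and prove
Theorem~\ref{thm:power}.  Section~\ref{sec:upper} contains the upper bound of
Theorem~\ref{thm:main}.  Section~\ref{sec:lower} contains the lower bound and
Corollary~\ref{cor:main}.  In section~\ref{sec:quadric}, we prove
Theorem~\ref{thm:quadric}.

\section{Syzygies of rational sphere maps}\label{sec:syzygies}

We work in homogeneous coordinates.  On $\C^{n+1}$, put
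\[
\inner{z,w}=-z_0\bar w_0+z_1\bar w_1+\dots+z_n\bar w_n .
\]
Let $V$ be a space of dimension $N+1$ with a nondegenerate hermitian form,
also written $\inner{\cdot,\cdot}$.
A rational map of degree $d$ from the sphere to a hyperquadric is given by a
homogeneous polynomial map $F\colon\C^{n+1}\to V$ of degree $d$ that takes null
vectors to null vectors and whose components have no common factor.
For a proper map of balls, $V$ has signature $(N,1)$.  By polarization,
\begin{equation}\label{eq:polar}
\inner{z,w}=0\quad\Longrightarrow\quad\inner{F(z),F(w)}=0 .
\end{equation}
The first two lemmas hold in every signature.

\begin{definition}
For $z,\xi\in\C^{n+1}$ and $k\geq1$, let $Z_k(z,\xi)$ be the space of
polynomials $\lambda(t)$ of degree less than $k$, with values in $V^*$, such
that $\lambda(t)\bigl(F(z+t\xi)\bigr)=0$ for all $t\in\C$.  Put
\[
V_k(z,\xi)=\{v\in V:\lambda(0)(v)=0\text{ for all }\lambda\in Z_k(z,\xi)\}.
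\]
\end{definition}

Thus $V_1(z,\xi)$ is the span of the vectors $F(z+t\xi)$, and
$V_1\supset V_2\supset\dots\supset\C F(z)$.
These spaces do not change when $\xi$ is rescaled.

\begin{lemma}\label{lem:filtration}
There are a nonempty Zariski open set $\Omega$ of linearly independent pairs
$(z,\xi)$ with $F(z)\neq0$, and integers
$\varphi_1\geq\varphi_2\geq\dots\geq0$, with the following properties.
\begin{enumerate}
\item On $\Omega$, the spaces $V_k$ form an algebraic vector bundle of rank
$\varphi_k+1$.
\item $\sum_{k\geq1}\varphi_k=d$.
\item If $\sigma$ is a local holomorphic section of $V_{k+1}$, then each
$\partial\sigma/\partial\xi_j$ is a section of $V_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The zero set of $F$ in $\bP^n$ has codimension at least two, so for general
$(z,\xi)$ it misses the line through $z$ and $\xi$.
On that line, $F$ defines a surjection $V^*\otimes\cO\to\cO(d)$.  Its kernel
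splits as $\bigoplus_{i=1}^N\cO(-d_i)$, where $d_i\geq0$ and $\sum d_i=d$.
The space $Z_k$ consists of the sections of $\bigoplus\cO(k-1-d_i)$.
So the dimensions of $Z_1,\dots,Z_{d+1}$ determine the $d_i$.  Let $\Omega$ be
the set of pairs as above for which these dimensions are minimal.
On $\Omega$, each $Z_k$ is the kernel of a polynomial matrix of constant rank,
and so it is a vector bundle.
The values $\lambda(0)$, for $\lambda\in Z_k$, form a space of dimension
$\#\{i:d_i<k\}$.  Hence (i) and (ii) hold with $\varphi_k=\#\{i:d_i\geq k\}$.

The operator $D=\partial/\partial\xi_j-t\,\partial/\partial z_j$ annihilates
$F(z+t\xi)$.  If $\lambda$ is a local section of $Z_k$, it follows that
$D\lambda$ is a section of $Z_{k+1}$.  Its value at $t=0$ is
$\partial\lambda(0)/\partial\xi_j$.  So a section $\sigma$ of $V_{k+1}$ is
annihilated by both $\lambda(0)$ and $\partial\lambda(0)/\partial\xi_j$.
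Differentiating $\lambda(0)(\sigma)=0$ gives
$\lambda(0)(\partial\sigma/\partial\xi_j)=0$, which is (iii).
\end{proof}

We use the Loomis--Whitney inequality~\cite{LW} in the following form.
Let $X\subset\mathbb Z^n$ be finite, and fix a basis of $\mathbb Z^n$.  If for
each basis vector at most $M$ lines parallel to it meet $X$, then
$(\#X)^{n-1}\leq M^n$.  We write $\bN=\{0,1,2,\dots\}$, and $\be_i$ denotes the
$i$th standard basis vector.

\begin{lemma}\label{lem:tail}
Suppose that for some $(z,\xi)\in\Omega$, the only vectors of $V_1(z,\xi)$
orthogonal to $F(z^\perp)$ are the multiples of $F(z)$.  Then for every
$r\geq1$,
\[
\sum_{k\geq r}\varphi_k\leq\varphi_r^{\,n/(n-1)} .
\]
\end{lemma}

\begin{proof}
Complete $z$ and $\xi^0=\xi$ to a basis $z,\xi^0,\dots,\xi^{n-1}$ of
$\C^{n+1}$.  The functions $x_i=\inner{\xi^i,w}$ are conjugate linear
coordinates for $w\in z^\perp$.
For $v\in V$, let $\Psi v$ be the restriction of $\inner{v,F(w)}$ to $z^\perp$.
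It is a form of degree $d$ in $x_0$ and $x'=(x_1,\dots,x_{n-1})$.
By \eqref{eq:polar}, we have $\Psi F(z)=0$.
For $\zeta$ near $0$ in $\C^{n-1}$, put
\[
\xi(\zeta)=\xi^0+\sum_{i=1}^{n-1}\zeta_i\xi^i,
\qquad
L=\inner{\xi(\zeta),w}=x_0+\sum_{i=1}^{n-1}\zeta_ix_i .
\]
Let $\mathbb K$ be the field of germs of meromorphic functions of $\zeta$ at
$0$.  Let $W_k\subset\mathbb K[x]$ be the $\mathbb K$-span of the forms
$\Psi\sigma$, where $\sigma$ runs over the germs of holomorphic sections of
$V_k(z,\xi(\zeta))$.
The hypothesis gives $\dim_{\mathbb K}W_k=\varphi_k$, and
Lemma~\ref{lem:filtration} gives
$\frac{\partial}{\partial\zeta_i}W_{k+1}\subset W_k$.
Where $L=0$, the vector $w$ is orthogonal to both $z$ and $\xi(\zeta)$.
So by \eqref{eq:polar}, every element of $W_1$ is divisible by $L$.

Each nonzero $g\in W_1$ therefore has a unique expansion
\[
g=\sum_{\alpha\in\bN^{n-1},\ \abs\alpha<d}g_\alpha\,L^{d-\abs\alpha}(x')^\alpha,
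\qquad g_\alpha\in\mathbb K .
\]
Let $\operatorname{in}(g)$ be the largest $\alpha$ with $g_\alpha\neq0$ in the
graded lexicographic order.  We have
\[
\frac{\partial g}{\partial\zeta_i}
=\sum_\alpha\frac{\partial g_\alpha}{\partial\zeta_i}L^{d-\abs\alpha}(x')^\alpha
+\sum_\alpha(d-\abs\alpha)\,g_\alpha\,L^{d-\abs\alpha-1}(x')^{\alpha+\be_i},
\]
so the largest exponent in $\partial g/\partial\zeta_i$ is
$\operatorname{in}(g)+\be_i$.
By Gaussian elimination, the set $M_k=\operatorname{in}(W_k\setminus\{0\})$ has
$\varphi_k$ elements.  It contains $M_{k+1}$ and each of the translates
$M_{k+1}+\be_i$.

Consider $X=\{(\alpha,k):k\geq r,\ \alpha\in M_k\}$.
The vectors $(0,-1)$ and $(\be_i,-1)$ form a basis of $\mathbb Z^n$.
A line parallel to one of them that meets $X$ also meets $M_r\times\{r\}$.
The Loomis--Whitney inequality gives $(\#X)^{n-1}\leq\varphi_r^n$.
\end{proof}

For the rest of this section and all of the next, $F$ comes from a proper map
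of balls.  The linearly independent pairs $(z,\xi)$ with
$\inner{z,z}=\inner{\xi,z}=0$ form a generic real submanifold of $\C^{2n+2}$,
because the forms $\inner{dz,z}$, $\inner{dz,\xi}$, and $\inner{d\xi,z}$ are
linearly independent there.  No nonzero holomorphic polynomial vanishes on a
generic submanifold, so one such pair lies in $\Omega$.
We fix its $z$, and we fix a complement $T$ of $\C z$ in $z^\perp$ that contains
its $\xi$.  Put
\[
\cN=F(z)^\perp/\C F(z).
\]
The hermitian forms are positive definite on $T$ and on $\cN$, and these spaces
have dimensions $n-1$ and $N-1$.

Call $\xi\in T$ \emph{good} if $(z,\xi)\in\Omega$.  The good vectors form a
nonempty Zariski open subset of $T$.  For good $\xi$, we have
$V_1(z,\xi)\subset F(z)^\perp$ by \eqref{eq:polar}, so
\[
E_k(\xi)=V_k(z,\xi)/\C F(z)
\]
is a subspace of $\cN$ of dimension $\varphi_k$.  If $\xi,\eta\in T$ are
orthogonal, then so are $z+t\xi$ and $z+t'\eta$ for all $t$ and $t'$.  Hence for
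good $\xi$ and $\eta$,
\begin{equation}\label{eq:orth}
\xi\perp\eta\quad\Longrightarrow\quad E_1(\xi)\perp E_1(\eta).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Almost every orthonormal basis of $T$ consists of good vectors.  So
\eqref{eq:orth} gives
\begin{equation}\label{eq:Delta}
\Delta:=N-1-(n-1)\varphi_1\geq0 .
\end{equation}
For good $\xi$, the space $V_1(z,\xi)$ lies in the span of $F(z^\perp)$.
A vector of $V_1(z,\xi)$ orthogonal to $F(z^\perp)$ is thus a null vector of
$F(z)^\perp$, and so it is a multiple of $F(z)$.
Therefore Lemma~\ref{lem:tail} applies to every rational proper map of balls.
Taking $r=1$, we get
$d\leq\varphi_1^{n/(n-1)}\leq\bigl(\frac{N-1}{n-1}\bigr)^{n/(n-1)}$.
\end{proof}

\section{Degree bounds in large source dimension}\label{sec:upper}

This section has two parts.  The first proves an inequality for matrix valued
functions on projective space.  The second applies it to the projections onto
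the spaces $E_k(\xi)$.  The letter $C$ denotes absolute constants, which may
change from line to line.

\subsection{An inequality on projective space}

Give $\bP^\nu$ its unitarily invariant probability measure, and represent its
points by unit vectors.  We recall some standard facts (see~\cite{DGS}).
The space $L^2(\bP^\nu)$ is the orthogonal sum over $j\geq0$ of the spaces of
harmonic polynomials of bidegree $(j,j)$.
For $0\leq t\leq1$, let $\mathcal M_t$ be the operator that averages a function
over the set of $\eta$ with $\abs{\inner{\xi,\eta}}^2=t$.  On the $j$th summand,
$\mathcal M_t$ is multiplication by the normalized Jacobi polynomial
\begin{equation}\label{eq:jacobi}
R_j(t)=\frac{P_j^{(\nu-1,0)}(2t-1)}{\binom{j+\nu-1}{j}}
=\lambda_j\,{}_2F_1(-j,j+\nu;1;t),
\qquad
\lambda_j=\frac{(-1)^j}{\binom{j+\nu-1}{j}} .
\end{equation}
For a function $A$ whose values are hermitian matrices, write
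$\norm A^2=\int\tr A^2$.  Let $A_j$ be the $j$th component of $A$, so that $A_0$
is its mean, and put $A_{\geq2}=A-A_0-A_1$.

\begin{lemma}\label{lem:LP}
Let $\nu\geq10$, $r_0=\lfloor\frac{\nu-1}2\rfloor$, and $2\leq r\leq r_0$.
Let $A$ and $B$ be bounded measurable functions on $\bP^\nu$ whose values are
hermitian matrices of the same size.  Suppose that
$\abs{\tr(A(\xi)B(\eta))}\leq K\abs{\inner{\xi,\eta}}^{2r}$ for some $K$ and
for all $\xi$ and $\eta$ in a subset of $\bP^\nu$ of full measure.  Then
\begin{enumerate}
\item $\abs{\tr(A_0B_0)}\leq2\binom{\nu-1}{r}^{-1}\norm{A_{\geq2}}\norm{B_{\geq2}}$,
\item if $r=r_0$, then $\abs{\tr(A_0B_0)}\leq C2^{-\nu}\norm A\norm B$.
\end{enumerate}
\end{lemma}

The number $2^{-\nu}$ is the measure of the cap $\abs{\xi_0}^2>\frac12$, which
contains no two orthogonal vectors.  For the use of spherical harmonics to bound
the measure of sets without orthogonal pairs, see~\cite{DP}.

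\begin{proof}
Put $c_j=\int\tr(A_jB_j)$.  By the Cauchy--Schwarz inequality,
\[
\sum_{j\geq0}\abs{c_j}\leq\norm A\norm B,
\qquad
S:=\sum_{j\geq2}\abs{c_j}\leq\norm{A_{\geq2}}\norm{B_{\geq2}} .
\]
The hypothesis gives $\sum_jc_jR_j(t)=\int\tr(A\,\mathcal M_tB)=O(t^r)$.

We first differentiate this relation.  Writing $(x)_i$ for the rising factorial,
we have
\[
R_j^{(i)}(t)=\abs{\lambda_j}\,(j+\nu)_i\,P_{j-i}^{(\nu-1+i,\,i)}(2t-1)
\qquad(j\geq i).
\]
For fixed $\alpha,\beta\geq0$, the polynomial $P_j^{(\alpha,\beta)}$ is
$O(j^\beta)$ uniformly on $[-1,0]$; see~\cite[Theorem~7.32.2]{Sz}.
So for fixed $\nu$ and $i$, we have $R_j^{(i)}=O(j^{2i-\nu+1})$ on
$[0,\frac12]$.  This is bounded in $j$ when $i<r$.
We may therefore differentiate term by term, and $\sum_jc_jR_j^{(i)}(0)=0$ for
$i<r$.  With $\mu_j=j(j+\nu)$, formula \eqref{eq:jacobi} gives
$i!\,R_j^{(i)}(0)=\lambda_j\prod_{l<i}(\mu_l-\mu_j)$.  Thus
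\begin{equation}\label{eq:moments}
\sum_jc_j\lambda_j\,\pi(\mu_j)=0
\quad\text{for every polynomial $\pi$ of degree less than $r$.}
\end{equation}

Next we turn these equations into zeros of a holomorphic function.
Put $q_i=\frac i{\nu+i}$ for $i\geq0$, put $p_a=\frac a{\nu-a}$ for
$1\leq a\leq r$, and define
\[
\psi_j(\zeta)=\frac{1-q_j}{1+q_j\zeta}\prod_{i=0}^{j-1}\frac{\zeta+q_i}{1+q_i\zeta},
\qquad
H(\zeta)=\sum_{j\geq0}(-1)^jc_j\psi_j(\zeta).
\]
We have $\abs{\psi_j}\leq1$ on the closed unit disc.  So $H$ is continuous there
and holomorphic inside.  Since $q_0=0$, we have $H(0)=c_0$.
Substituting $\zeta=p_a$ and using $(j+i)(j+\nu-i)=\mu_j+i(\nu-i)$, we find
\[
\psi_j(p_a)=\frac{(a)_j}{(\nu+1-a)_j}
=\abs{\lambda_j}\prod_{i=1}^{a-1}\frac{\mu_j+i(\nu-i)}{i(\nu-i)} .
\]
By \eqref{eq:moments}, $H$ vanishes at the points $p_1,\dots,p_r$ of $(0,1)$.
It is therefore divisible by the Blaschke product
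\[
\Theta(\zeta)=\prod_{a=1}^r\frac{\zeta-p_a}{1-p_a\zeta},
\qquad\text{for which}\qquad
\abs{\Theta(0)}=\binom{\nu-1}{r}^{-1}.
\]
The maximum principle gives $\abs{c_0}\leq\abs{\Theta(0)}\sum_j\abs{c_j}$.
The numbers $\psi_j(p_a)$ decrease in $j$, so the equations $H(p_1)=H(p_2)=0$
imply
\[
\Bigl\lvert c_0-\frac{c_1}\nu\Bigr\rvert\leq\frac{2S}{\nu(\nu+1)},
\qquad
\Bigl\lvert c_0-\frac{2c_1}{\nu-1}\Bigr\rvert\leq\frac{6S}{\nu(\nu-1)} .
\]
Hence $\abs{c_1}\leq\frac{8S}{\nu+1}$ and $\abs{c_0}\leq\frac{10S}{\nu(\nu+1)}$.
As $\nu\geq10$, we get $\sum_j\abs{c_j}\leq2S$.  This proves (i).

Now let $r=r_0$.  The mean value property for $(1-\zeta^2)H/\Theta$ gives
\[
\frac{c_0}{\Theta(0)}=\frac1\pi\sum_j(-1)^jc_j\operatorname{Re}I_j,
\qquad
I_j=\int_0^\pi(1-e^{2i\theta})\,\frac{\psi_j(e^{i\theta})}{\Theta(e^{i\theta})}\,d\theta .
\]
By Stirling's formula, $\abs{\Theta(0)}\leq C\sqrt\nu\,2^{-\nu}$.  So it is
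enough to prove that $\abs{I_j}\leq C/\sqrt\nu$ for all $j$.

Write the integrand as $g(\theta)e^{i\Phi(\theta)}$, where $\Phi$ is real and
\[
g(\theta)=(1-e^{2i\theta})\,\frac{1-q_j}{1+q_je^{i\theta}} .
\]
Since $\abs{1+q_je^{i\theta}}\geq\max\{1-q_j,\sin\theta\}$, we have
$\abs g\leq2\sin\theta$ and $\abs{g'}\leq4$.
In terms of the Poisson kernel
$\mathcal P(p,\theta)=\frac{1-p^2}{1-2p\cos\theta+p^2}$,
\[
\Phi'(\theta)=\sum_{l=0}^{j-1}\mathcal P(-q_l,\theta)-\sum_{a=1}^{r_0}\mathcal P(p_a,\theta).
\]
On $(0,\pi)$, all the functions $\mathcal P(-q_l,\cdot)$ and
$-\mathcal P(p_a,\cdot)$ are nondecreasing.
Keep only the terms with $\frac\nu5\leq a\leq\frac\nu3$, for which
$\frac14\leq p_a\leq\frac12$.  We obtain, uniformly in $j$,
\[
\Phi''(\theta)\geq\sum_{\nu/5\leq a\leq\nu/3}\frac{2p_a(1-p_a^2)\sin\theta}{(1+p_a)^4}
\geq\frac{\nu\sin\theta}{C}.
\]
Van der Corput's lemma~\cite[Chapter~VIII, \S1.2]{St} says that if
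$\Phi''\geq\kappa>0$ on an interval $J$, then
\[
\Bigl\lvert\int_Jge^{i\Phi}\Bigr\rvert
\leq C\kappa^{-1/2}\Bigl(\sup_J\abs g+\int_J\abs{g'}\Bigr).
\]
For $l\geq0$, the part of $(0,\pi)$ where $2^{-l-1}\leq\sin\theta\leq2^{-l}$
consists of at most two intervals, each of length at most $C2^{-l}$.
It contributes at most $C\nu^{-1/2}2^{-l/2}$ to $\abs{I_j}$.
Summing over $l$ proves (ii).
\end{proof}

\subsection{The upper bound}

We return to the notation of section~\ref{sec:syzygies}.  For good $\xi$, let
$\Pi_k(\xi)$ be the orthogonal projection of $\cN$ onto $E_k(\xi)$.

\begin{lemma}\label{lem:order}
Let $n\geq3$ and $k,l\geq1$.  There is a constant $K$ such that for all good
unit vectors $\xi$ and $\eta$,
\[
0\leq\tr\bigl(\Pi_k(\xi)\Pi_l(\eta)\bigr)\leq K\abs{\inner{\xi,\eta}}^{2(k+l-1)} .
\]
\end{lemma}

\begin{proof}
Use orthonormal coordinates on $T$, and put $\rho=\inner{\xi,\eta}$.
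Let $\sigma$ and $\tau$ be local holomorphic sections of $E_k$ and $E_l$ near
two orthogonal good vectors.  The function $h=\inner{\sigma(\xi),\tau(\eta)}$ is
holomorphic in $(\xi,\bar\eta)$.  We claim that $\rho^{k+l-1}$ divides $h$.

Suppose that $h=\rho^mh_1$ with $0\leq m\leq k+l-2$.  Write $m=a+b$ with $a<k$
and $b<l$, and choose indices $i$ and $j$ with $\bar\eta_i\neq0$ and
$\xi_j\neq0$.  By Lemma~\ref{lem:filtration}, the derivatives
$\partial_{\xi_i}^a\sigma$ and $\partial_{\eta_j}^b\tau$ are sections of $E_1$.
So \eqref{eq:orth} shows that where $\rho=0$,
\[
0=\partial_{\xi_i}^a\partial_{\bar\eta_j}^bh=m!\,\bar\eta_i^{\,a}\xi_j^b\,h_1 .
\]
Hence $\rho$ divides $h_1$, and the claim follows by induction.

It remains to make the estimate uniform.  By Hironaka's theorem, there are a
smooth projective variety $Y$ and a birational morphism $Y\to\bP(T)$ such that
$E_k$ and $E_l$ extend to holomorphic subbundles of $Y\times\cN$.
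Outside a proper closed algebraic subset $Y_0\subset Y$, this morphism is an
isomorphism onto a set of good points.
Near any two points of $Y$, choose holomorphic lifts $\xi$ and $\eta$ to
$T\setminus\{0\}$, and sections $\sigma$ and $\tau$ of the extended bundles.
Then $h$ and $\rho$ are local holomorphic functions on $Y\times\overline Y$,
where the bar denotes the conjugate complex structure.
By the claim, $h/\rho^{k+l-1}$ is holomorphic outside
\[
\{\rho=0\}\cap\bigl((Y_0\times\overline Y)\cup(Y\times\overline{Y_0})\bigr).
\]
This set has codimension at least two, since $\rho$ does not vanish identically
when either variable is fixed.  So $h/\rho^{k+l-1}$ extends holomorphically
across it.

Finally, $\tr(\Pi_k(\xi)\Pi_l(\eta))$ is locally comparable to
$\sum\abs{\inner{\sigma,\tau}}^2$, where $\sigma$ and $\tau$ run over frames of
the extended bundles.  The lemma follows from the compactness of
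$Y\times\overline Y$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
By Theorem~\ref{thm:power}, we may assume that $n$ is larger than any given
absolute constant.  Put $\nu=n-2$, so that $\bP(T)=\bP^\nu$.  Put $B=\Pi_1$ and
\[
G=I-B-\nu\,\mathcal M_0B .
\]
Then $G(\xi)$ is the average of $I-\sum_i\Pi_1(\xi^i)$ over the orthonormal
bases $\xi^0,\dots,\xi^\nu$ of $T$ with $\xi^0=\xi$.
By \eqref{eq:orth} and \eqref{eq:Delta}, for almost every $\xi$ this is an
average of orthogonal projections of rank $\Delta$.  Therefore
$\norm G^2\leq\Delta$.

The components of $G$ are $G_0=I-(n-1)B_0$ and $G_j=-(1+\nu\lambda_j)B_j$ for
$j\geq1$.  Since $\abs{\nu\lambda_j}\leq\frac2{\nu+1}$ for $j\geq2$, we get
\[
\tr G_0^2\leq\Delta,\qquad\norm{B_{\geq2}}\leq2\sqrt\Delta .
\]
Let $2\leq k\leq r_0$ and $A=\Pi_k$, so that $\norm A^2=\tr A_0=\varphi_k$.
By Lemma~\ref{lem:order}, part (i) of Lemma~\ref{lem:LP} applies to $A$ and $B$
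with $r=k$.  Hence
\begin{equation}\label{eq:phik}
\begin{split}
\varphi_k&=\tr(A_0G_0)+(n-1)\tr(A_0B_0)\\
&\leq\sqrt{\Delta\tr A_0^2}+4(n-1)\binom{\nu-1}{k}^{-1}\sqrt{\Delta\varphi_k}.
\end{split}
\end{equation}
Since $2k-1\geq3$, part (i) also applies to the pair $A,A$ with $r=3$.  It gives
$\tr A_0^2\leq Cn^{-3}\varphi_k$.  When $k=r_0$, part (ii) gives
$\tr A_0^2\leq C2^{-n}\varphi_k$.
Inserting these estimates in \eqref{eq:phik}, we obtain
\[
\varphi_2\leq Cn^{-2}\Delta,
\qquad
\varphi_3\leq Cn^{-3}\Delta,
\qquad
\varphi_{r_0}\leq C2^{-n}\Delta .
\]
The $\varphi_k$ decrease, so for large $n$,
\[
\sum_{2\leq k<r_0}\varphi_k\leq\varphi_2+n\varphi_3\leq\frac{\Delta}{2(n-1)} .
\]
By Lemma~\ref{lem:tail}, there is an absolute constant $C_0$ such that
\[
\sum_{k\geq r_0}\varphi_k\leq\varphi_{r_0}^{\,n/(n-1)}\leq C_02^{-n}N^{1/(n-1)}\Delta .
\]
Adding $\varphi_1=\frac{N-1-\Delta}{n-1}$ gives
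\[
d\leq\frac{N-1}{n-1}+\Delta\Bigl(C_02^{-n}N^{1/(n-1)}-\frac1{2(n-1)}\Bigr).
\]
If the expression in parentheses is not positive, then $d\leq\frac{N-1}{n-1}$.
Otherwise $\frac1{n-1}<2C_02^{-n}N^{1/(n-1)}$, and so
$d\leq3C_02^{-n}N^{n/(n-1)}$.
\end{proof}

\section{Polynomial sphere maps of large degree}\label{sec:lower}

One can change a sphere map by adding to its squared norm a small multiple of a
hermitian form that vanishes on the sphere.  This is how D'Angelo's partial
tensor products and the convex families of~\cite{DL1} work; see also~\cite{DA}.
We apply the idea to maps that depend linearly on a vector parameter.  The forms
we add come from high powers of $\norm z^2-1$, and each of them raises the
degree in all coordinates of the parameter at once.  At the end, a substitution
for the parameter makes these degrees add up.

Fix integers $u,\ell\geq1$, and put
\[
s=nu,\qquad a=\binom{s+n}{n},\qquad b=\binom{2s+n}{n-1}.
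\]
So $a$ counts the $\alpha\in\bN^n$ with $\abs\alpha\leq s$, and $b$ counts those
with $\abs\alpha=2s+1$.
Let $\cH$ be the space of complex polynomials of degree at most $s$ in $n$
variables.  List the points $\ell\be_1+\alpha$ with $\abs\alpha\leq s$ as
$\gamma_1,\dots,\gamma_a$.
By Newton interpolation, evaluation at these points is an isomorphism from $\cH$
onto $\C^a$.  Put $\norm P^2=\sum_i\abs{P(\gamma_i)}^2$.

\begin{definition}
Let $W$ be a finite dimensional space of functions of $(z,P)\in\C^n\times\cH$
that are polynomial in $z$ and linear in $P$.  We call $W$ \emph{admissible} if
it has a basis $w_1,\dots,w_m$ such that
\[
\sum_j\abs{w_j(z,P)}^2=\norm P^2
\quad\text{for all }z\in S^{2n-1}\text{ and }P\in\cH .
\]
For a linear map $\Lambda\colon\cH\to\cH$ and $\alpha\in\bN^n$, we write
$[\Lambda,\alpha]$ for the function $(z,P)\mapsto(\Lambda P)(\alpha)\,z^\alpha$.
\end{definition}

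The space $\cH^*$ of functions independent of $z$ is admissible.

\begin{lemma}\label{lem:layer}
Suppose that $\deg\Lambda P\leq\sigma$ for all $P\in\cH$.  Let $L\geq2\sigma$
and $\gamma\in\bN^n$.  Suppose that $W$ is admissible and contains
$[\Lambda,\gamma+\alpha]$ for all $\abs\alpha\leq L$.  Then the span of $W$ and
the functions $[\Lambda,\gamma+\alpha]$ with $\abs\alpha=L+1$ is admissible.
\end{lemma}

\begin{proof}
Write
\[
x^\gamma(x_1+\dots+x_n-1)^{L+1}=\sum_{\abs\alpha\leq L+1}c_\alpha x^{\gamma+\alpha}.
\]
The $c_\alpha$ are real, and they are positive when $\abs\alpha=L+1$.
For fixed $P$, the function $\pi=\abs{\Lambda P}^2$ is a polynomial on
$\mathbb R^n$ of degree at most $L$.  Apply the differential operator
$\pi(x_1\partial_1,\dots,x_n\partial_n)$ to both sides.  Its order is at most
$L$, so the left side still vanishes where $\sum x_i=1$.  On the right side, it
multiplies $x^{\gamma+\alpha}$ by $\pi(\gamma+\alpha)$.
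Setting $x_i=\abs{z_i}^2$, we find that
$\sum_\alpha c_\alpha\abs{[\Lambda,\gamma+\alpha]}^2=0$ on the sphere.
So on the sphere, for every $\varepsilon>0$,
\[
\norm P^2=
\Bigl(\sum_j\abs{w_j}^2+\varepsilon\sum_{\abs\alpha\leq L}c_\alpha\abs{[\Lambda,\gamma+\alpha]}^2\Bigr)
+\varepsilon\sum_{\abs\alpha=L+1}c_\alpha\abs{[\Lambda,\gamma+\alpha]}^2 .
\]
For small $\varepsilon$, the expression in parentheses is a positive definite
hermitian form in $w_1,\dots,w_m$.  The right side is then a sum of squared
moduli of functions that span the enlarged space.  A unitary transformation
takes this list of functions to a basis followed by zeros.
\end{proof}

To apply the lemma with $\Lambda$ equal to the identity, we need a starting
space that is not too large.  We build one by repeatedly doubling the degree.

\begin{lemma}\label{lem:start}
There is an admissible space of dimension at most $(\log_2s+2)(60u)^n$ that
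contains $[\mathrm{id},\alpha]$ for all $\abs\alpha\leq2s$.
\end{lemma}

\begin{proof}
Write $P(y)=\sum_\beta P_\beta y^\beta$.  For $j\geq0$ and $\beta\in2^j\bN^n$,
define
\[
(\Lambda_{j,\beta}P)(y)=\sum_{\kappa\in\{0,\dots,2^j-1\}^n}P_{\beta+\kappa}\,y^\kappa .
\]
This polynomial is zero if $\abs\beta>s$, and its degree is at most
$\sigma_j=\min\{s,n(2^j-1)\}$.  Splitting a cube into $2^n$ smaller cubes gives
\begin{equation}\label{eq:dyadic}
[\Lambda_{j+1,\beta},\alpha]
=\sum_{\kappa\in\{0,2^j\}^n}\alpha^\kappa\,[\Lambda_{j,\beta+\kappa},\alpha],
\end{equation}
where the coefficients $\alpha^\kappa$ are constants.

We construct admissible spaces $W_j$ that contain $[\Lambda_{j,\beta},\alpha]$
for all $\beta$ and all $\abs\alpha\leq2\sigma_j$.  Take $W_0=\cH^*$.
Given $W_j$, apply Lemma~\ref{lem:layer} to each $\Lambda_{j,\beta}$ in turn,
with $\gamma=0$ and $L=2\sigma_j,\dots,2\sigma_{j+1}-1$.
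By \eqref{eq:dyadic}, the resulting space serves as $W_{j+1}$.
Since $\binom{m+n}{n}\leq e^n(1+\frac mn)^n$, the dimension increases by at most
\[
\binom{\lfloor s/2^j\rfloor+n}{n}\binom{2\sigma_{j+1}+n}{n}
\leq e^{2n}\Bigl(\Bigl(1+\frac u{2^j}\Bigr)\Bigl(1+\frac{2\sigma_{j+1}}n\Bigr)\Bigr)^n .
\]
If $2^j\leq u$, the inner product is at most $\frac{2u}{2^j}\cdot2^{j+2}=8u$.
Otherwise it is at most $2(1+2u)\leq8u$.  So each step adds at most
$(8e^2u)^n\leq(60u)^n$ dimensions.  We also have $\dim W_0\leq(60u)^n$.
For $j=\lfloor\log_2s\rfloor+1$, the map $\Lambda_{j,0}$ is the identity and
$\sigma_j=s$.
\end{proof}

\begin{proposition}\label{prop:example}
There is a polynomial proper map $f\colon\bB_n\to\bB_M$ with $f(0)=0$,
\[
\deg f\geq a\ell,
\qquad\text{and}\qquad
M\leq b\ell+(\log_2s+3)(60u)^n .
\]
\end{proposition}

\begin{proof}
Start with the space of Lemma~\ref{lem:start}.  Apply Lemma~\ref{lem:layer} with
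$\Lambda=\mathrm{id}$, $L=2s$, and $\gamma=t\be_1$, for $t=0,\dots,\ell-1$ in
this order.  Each step supplies the hypothesis of the next and adds at most $b$
dimensions.  We arrive at an admissible space that contains all the functions
$P(\gamma_i)z^{\gamma_i}$ and has dimension $m\leq b\ell+(\log_2s+2)(60u)^n$.
For small $\varepsilon>0$, it therefore has a basis $v_1,\dots,v_m$ such that
for $z$ on the sphere and all $P\in\cH$,
\begin{equation}\label{eq:telescope}
\sum_{i=1}^a\abs{P(\gamma_i)}^2-\sum_{i=1}^a\abs{\varepsilon z^{\gamma_i}P(\gamma_i)}^2
=\sum_{j=1}^m\abs{v_j(z,P)}^2 .
\end{equation}
Define monomials by $h_1=z_1$ and $h_{i+1}=\varepsilon z^{\gamma_i}h_i$.
Let $P_z\in\cH$ be determined by $P_z(\gamma_i)=h_i(z)$ for $i=1,\dots,a$.
It depends polynomially on $z$, and it is zero when $z=0$.
For $P=P_z$, the left side of \eqref{eq:telescope} telescopes to
$\abs{z_1}^2-\abs{h_{a+1}}^2$.  So the polynomial map
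\[
f(z)=\bigl(z_2,\dots,z_n,\ h_{a+1}(z),\ v_1(z,P_z),\dots,v_m(z,P_z)\bigr)
\]
takes the sphere to the sphere and fixes the origin.  By the maximum principle,
it is a proper map of balls.  It has $n+m$ components, and
$\deg h_{a+1}=1+\sum_i\abs{\gamma_i}\geq a\ell$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Put
\[
y=\frac1{60}\Bigl(\frac N{4\log_2N}\Bigr)^{1/n}.
\]
We find a map of degree at least $2^{-n-2}Ny$, which proves the bound with
$c=\frac1{480}$.  If $y<1$, a Whitney map suffices, because
$\lfloor\frac{N-1}{n-1}\rfloor\geq\frac N{2n}$.

Suppose that $y\geq1$, and take $u=\lfloor y\rfloor$.  Both $s$ and $b$ are at
most $(60u)^n$, which is at most $N/(4\log_2N)$.  Hence
$(\log_2s+3)(60u)^n\leq N/2$, and $\ell=\lfloor\frac N{2b}\rfloor$ is at least
$\frac N{4b}$.  After we add zero components, Proposition~\ref{prop:example}
gives a map to $\bB_N$.  Since
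\[
\frac ab=\frac{s+1}{n}\prod_{i=2}^n\frac{s+i}{2s+i}\geq2^{1-n}u\geq2^{-n}y,
\]
its degree is at least $a\ell\geq2^{-n-2}Ny$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Note that $\frac Nn\leq\frac{N-1}{n-1}<\frac{2N}n$.
If $N\leq2^{An^2}$, then $N^{1/(n-1)}\leq4^AN^{1/n}$ and
$(\log_2N)^{1/n}\leq3\sqrt A$.  Together with the Whitney maps,
Theorem~\ref{thm:main} then gives (i).

For (ii), we may assume that the constant $C$ of the theorem is at least $1$.
The upper bound equals $\frac{N-1}{n-1}$ when
$N\leq\bigl(\frac{2^n}{Cn}\bigr)^{n-1}$, and in particular when
$N^{1/n}\leq\frac{2^n}{2Cn}$.
The lower bound exceeds $\frac{N-1}{n-1}$ when
$(N/\log_2N)^{1/n}\geq\frac2c\cdot\frac{2^n}n$.  The left side of this
inequality increases with $N$.  At $N=(c_22^n/n)^n$, with $c_2\geq1$, it is at
least
\[
\frac{c_2}{3\sqrt{1+\log_2c_2}}\cdot\frac{2^n}n ,
\]
which suffices if $c_2$ is large.  Part (iii) is immediate from the lower bound.
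\end{proof}

\section{Rational maps to hyperquadrics}\label{sec:quadric}

By \eqref{eq:polar}, the map given by $F$ is nondegenerate exactly when
$F(z^\perp)$ spans $F(z)^\perp$ for general $z$.  In that case the hypothesis of
Lemma~\ref{lem:tail} holds, and
$d\leq\varphi_1^{n/(n-1)}\leq N^{n/(n-1)}$.  This is the first part of
Theorem~\ref{thm:quadric}.  For the second part, we combine a map of low degree
with a map of high degree.  Below, a dot denotes the standard bilinear product.

\begin{lemma}\label{lem:pair}
Let $k\geq2$ and $b=\binom{k+n-1}{n-1}$.  There are homogeneous polynomial maps
$f,g\colon\C^{n+1}\to\C^{b+1}$, of degrees $k$ and $kb/n$, each without a common
factor, such that
\begin{enumerate}
\item $f(z)\cdot g(w)=0$ whenever $z\cdot w=0$,
\item on a general hyperplane, the components of $f$ satisfy exactly one linear
relation up to scale, and so do the components of $g$.
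\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the bundle on $\bP^n$ whose fiber at $w$ is the space of
forms of degree $k$ on the hyperplane $\{z:z\cdot w=0\}$.
It is the $k$th symmetric power of $\C^{n+1}/\cO(-1)$, so it has rank $b$ and
degree $kb/n$.  It is generated by the forms of degree $k$ on $\C^{n+1}$.
Let $f_0,\dots,f_b$ be general such forms.
Among matrices of size $b\times(b+1)$, those of rank less than $b$ have
codimension two.  So the map $\cO^{b+1}\to\mathcal S$ defined by the $f_i$ is
surjective outside a set $\Sigma$ of codimension at least two.
Let $g_0,\dots,g_b$ be its signed maximal minors.  They are forms of degree
$kb/n$ with no common factor, and $g(w)$ spans the kernel for $w\notin\Sigma$.
This proves (i), and (ii) for $f$.

Let $z$ be general and $H=\{w:z\cdot w=0\}$.  Then $\Sigma\cap H$ has codimension
at least two in $H$.  Suppose that $v\cdot g=0$ on $H$.
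The functional $v$ then descends to a homomorphism $\mathcal S\to\cO$ over
$H\setminus\Sigma$, which extends to $H$ by Hartogs' theorem.
Holomorphic functions on $H$ are constant, so we obtain a linear functional on
the forms of degree $k$.  It takes $f_i$ to $v_i$, and it annihilates every
multiple of a linear form that vanishes at $z$.  Hence it is a multiple of
evaluation at $z$, and $v\in\C f(z)$.
\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:quadric}]
Take $f$ and $g$ from Lemma~\ref{lem:pair} with $k\geq n$, and put
$h(w)=\overline{g(-\bar w_0,\bar w_1,\dots,\bar w_n)}$.
Then $f(z)\cdot\overline{h(w)}=0$ whenever $\inner{z,w}=0$.
Give $\C^{b+1}\oplus\C^{b+1}$ the hermitian form
\[
\inner{(x,y),(x',y')}=x\cdot\overline{y'}+y\cdot\overline{x'} .
\]
Choose $\mu$ such that $A=f\cdot\bar\mu$ is not zero.
For general $\lambda$, the form $B=h\cdot\bar\lambda$ is coprime to $A$.
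Since $b>n$, we may also assume that $\lambda$ is not a multiple of a value of
$f$.  After we multiply $\lambda$ by a number of modulus one, the vector
$v=(\lambda,\mu)$ is null.  Put
\[
\widetilde F=(Bf,-Ah),\qquad V=v^\perp/\C v .
\]
The map $\widetilde F$ has values in $v^\perp$ and takes null vectors to null
vectors.  Let $F$ be the induced map to $V$.  The form on $V$ is nondegenerate
and $\dim V=2b$, so $N=2b-1$.

By the choice of $\lambda$, the map $F$ vanishes only where $\widetilde F$ does.
At such a point, $f=0$, or $h=0$, or $A=B=0$.  Each of these sets has codimension
at least two.  So $F$ has no common factor, and its degree is $d=k+kb/n$.

Let $z$ be general, so that $A$ and $B$ remain coprime on $z^\perp$.
A linear relation among the components of $\widetilde F$ on $z^\perp$ has the
form $B\,(\alpha\cdot f)=A\,(\beta\cdot h)$.  It holds exactly when
$\alpha\cdot f=tA$ and $\beta\cdot h=tB$ on $z^\perp$ for some $t\in\C$.
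By part (ii) of the lemma, these relations form a space of dimension three.
So $\widetilde F(z^\perp)$ spans a space of dimension $2b-1$.
This space is orthogonal to $(f(z),0)$, whereas
$\inner{(f(z),0),v}=A(z)\neq0$.  It therefore does not contain $v$, and its image
in $V$ is a hyperplane.  Thus $F$ is nondegenerate.

Finally, $b^{1/(n-1)}\leq e\,\frac{k+n-1}{n-1}\leq\frac{11k}n$, and so
\[
d\geq\frac{b^{n/(n-1)}}{11}\geq\frac{N^{n/(n-1)}}{44}.
\qedhere
\]
\end{proof}

\end{document}
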